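\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{corollary}[theo]{Corollary}
\newtheorem{conjecture}[theo]{Conjecture}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\B}{\mathscr{B}}
\newcommand{\M}{\mathscr{M}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\ind}[1]{\mathbf{1}_{#1}}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\tr}{tr}

\title[Twin $\B$-free integers without summability]{Twin $\B$-free Integers without Summability, and the Additive Divisor Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

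\begin{document}

\begin{abstract}
Let $\B$ be a set of pairwise coprime integers. When $\sum_{b\in\B}1/b$ converges, El Abdalaoui, Lema\'nczyk and de la Rue computed the density of twin $\B$-free integers. We find the asymptotic number of such pairs without any summability, assuming only that the primes in $\B$ have upper relative density less than~$1$.

This follows from an asymptotic formula for $\sum_{n\le X}f(n)g(n+h)$, valid for every fixed $h\ge1$ and all non-negative, divisor-bounded multiplicative functions $f,g$ with positive lower mean on the primes. Special cases are the Connors--Keating conjecture on pairs of sums of two squares, and the conjectured leading term of $\sum_{n\le X}\tau_k(n)\tau_l(n+h)$ for all $k$ and $l$.
\end{abstract}

\maketitle

\section{Introduction and overview of the paper}

The letter $p$ always denotes a prime. We write $\tau_k$ for the $k$-fold divisor function, $\tau:=\tau_2$, and $*$ for convolution. The mean value of an arithmetic function $f$ is
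\[
M_f(X):=\frac1X\sum_{n\le X}f(n).
\]

\subsection{Twin $\B$-free integers}

Let $\B\subset\{2,3,\ldots\}$ consist of pairwise coprime integers, and let $\eta$ be the indicator of the integers divisible by no element of $\B$. Under Erd\H os's condition $\sum_{b\in\B}1/b<\infty$, El Abdalaoui, Lema\'nczyk and de la Rue~\cite{alr} showed that every pattern has a frequency in $\eta$, as Mirsky~\cite{mirsky} had done for power-free numbers. For pairs, their formula can be written
\begin{equation}\label{eq:mirsky}
\lim_{X\to\infty}\frac{1}{X M_\eta(X)^2}\sum_{n\le X}\eta(n)\eta(n+h)=\prod_{b\in\B}\frac{1-t_b/b}{(1-1/b)^2},
\end{equation}
where $t_b=1$ if $b\mid h$, and $t_b=2$ otherwise.

When the series diverges, $\eta$ has density zero and its limiting measure is the point mass at the zero sequence (see~\cite{dkkl} for general $\B$-free systems). That measure carries no information on twins. Yet the product in~\eqref{eq:mirsky} converges for every $\B$, and it is the analogue of the Hardy--Littlewood constant for prime pairs. We study~\eqref{eq:mirsky} in this sparse situation. The large elements of $\B$ can then no longer be discarded, and the question becomes a binary problem on multiplicative functions.

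\subsection{Correlations of non-negative multiplicative functions}

Let $\M$ be the class of multiplicative functions $f$ such that $0\le f\le\tau^{C}$ for some $C$, and
\begin{equation}\label{eq:density}
\liminf_{x\to\infty}\frac{\log x}{x}\sum_{p\le x}f(p)>0.
\end{equation}
No regularity of the values $f(p)$ is required. For every fixed $h\ge1$ we prove the following.
\begin{itemize}
\item For all $f,g\in\M$, with an explicit singular series $\fS_{f,g}(h)$,
\[
\frac1X\sum_{n\le X}f(n)g(n+h)=\bigl(\fS_{f,g}(h)+o(1)\bigr)M_f(X)M_g(X)
\]
(Theorem~\ref{thm:main}).
\item If the primes in $\B$ have upper relative density less than $1$, the limit in~\eqref{eq:mirsky} exists. It has the predicted value unless a non-trivial Dirichlet character equals $1$ at essentially all the other primes (Theorem~\ref{thm:twin}).
\item The number of $n\le X$ such that $n$ and $n+1$ are both sums of two squares is asymptotic to $X/(2\log X)$. There is a similar formula for every shift (Corollary~\ref{cor:squares}).
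\item For all $k,l\ge2$ we have $\sum_{n\le X}\tau_k(n)\tau_l(n+h)\sim c_{k,l}(h)X(\log X)^{k+l-2}$, with the conjectured constant (Corollary~\ref{cor:divisor}).
\end{itemize}

The third statement was conjectured by Connors and Keating~\cite{ck}. The order of magnitude is due to Hooley~\cite{hooley} and Indlekofer~\cite{indlekofer}. The fourth is the leading-term form of the additive divisor conjecture (see~\cite{cg,ngthom}). It was proved by Ingham~\cite{ingham} for $k=l=2$, by Linnik~\cite{linnik} for $l=2$, and by Matom\"aki, Radziwi\l\l\ and Tao~\cite{mrt} for almost all shifts. Drappeau and Topacogullari~\cite{dt} treated a wide class of functions $f$ when $g=\tau$. We know of no earlier asymptotic formula for a fixed shift with $k,l\ge3$.

Our results concern pairs only, and give no lower-order terms. They are ineffective, since Siegel's theorem is used. The proof needs small prime factors in both $n$ and $n+h$, so it says nothing about twin primes.

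\subsection{The method}

For bounded multiplicative functions, Tao~\cite{tao} proved the two-point Elliott conjecture with logarithmic averages. Helfgott and Radziwi\l\l~\cite{hr} and Pilatte~\cite{pilatte} obtained quantitative results for the Liouville function from traces of divisibility graphs. Ordinary averages were reached recently by OpenAI~\cite{openai}; see also Lichtman~\cite{lichtman}. In our problem the main term differs from $X$ by a power of $\log X$, possibly a large one. The heart of the paper is therefore a multilinear estimate which saves any prescribed power of $\log X$ (Proposition~\ref{prop:typeII}).

Its proof starts with a dispersion step, which turns the shift $h$ into shifts $hj$, subject to a congruence modulo $j$ between two prime factors. We then multiply through by many auxiliary primes, to obtain a graph of large degree. We do not claim these two devices: we recall versions of them from~\cite{openai2} and~\cite{openai} respectively, although no result of those papers is used. What we add is that, in this graph, the two prime factors behave like independent labels on the vertices. A crude count of closed walks in the style of F\"uredi and Koml\'os~\cite{fk} then removes the congruence (Section~\ref{sec:decoupling}). The remaining average over $j$ is handled by the method of Matom\"aki and Radziwi\l\l~\cite{mr} (Section~\ref{sec:typeII}).

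In Section~\ref{sec:model} we use this estimate to replace $f$ and $g$ by explicit models. Their correlation is computed in Section~\ref{sec:evaluation}, and the consequences are drawn in Section~\ref{sec:consequences}.

\section{The correlation formula and some tools}

\subsection{The singular series}

For $f\in\M$, let $\Xi_f$ be the set of primitive Dirichlet characters $\chi$, the trivial one included, such that
\[
\sum_{p:\ \chi(p)\ne1}\frac{f(p)}p<\infty .
\]
It is a group. It is finite by~\eqref{eq:density}, since the primes annihilated by a subgroup of order $k$ have density $1/k$.

Write a primitive character as $\chi=\prod_p\chi_p$, where the conductor of $\chi_p$ is a power of $p$. For $x=p^vx_0\in\ZZ_p$, with $x_0$ a unit, set
\[
f_{\chi,p}(x):=\frac{f(p^v)}{m_p(f)}\,\chi_p(x_0)\prod_{p'\ne p}\ov{\chi_{p'}}(p)^v,
\qquad m_p(f):=\Bigl(1-\frac1p\Bigr)\sum_{v\ge0}\frac{f(p^v)}{p^v}.
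\]
Given $f,g\in\M$ and $h\ge1$, define
\[
\fS_w(\chi,\psi):=\prod_{p\le w}\int_{\ZZ_p}f_{\chi,p}(x)\,g_{\psi,p}(x+h)\,dx .
\]
For large $p$, the factor at $p$ is
\[
1+\frac{f(p)(\ov\chi(p)-1)+g(p)(\ov\psi(p)-1)}p+O(p^{-2}).
\]
Hence the product converges absolutely as $w\to\infty$ if $(\chi,\psi)\in\Xi_f\times\Xi_g$, and tends to $0$ otherwise. We put
\[
\fS_{f,g}(h):=\sum_{\chi\in\Xi_f}\sum_{\psi\in\Xi_g}\lim_{w\to\infty}\fS_w(\chi,\psi).
\]

\begin{theo}\label{thm:main}
Let $f,g\in\M$ and $h\ge1$. As $X\to\infty$,
\[
\frac1X\sum_{n\le X}f(n)g(n+h)=\bigl(\fS_{f,g}(h)+o(1)\bigr)M_f(X)M_g(X).
\]
\end{theo}

\subsection{Conventions and upper bounds}

From now on $X$ is large, and implied constants may depend on $f,g,h$ and on fixed exponents. We set
\[
L:=\log X,\qquad y:=\exp(L^{0.9}),\qquad \delta_f:=\exp\sum_{p\le X}\frac{f(p)-1}p\gg\frac1L .
\]
An integer is \emph{smooth} if all its prime factors are at most $y$, and \emph{rough} if they all exceed $y$. We write $f_y$ for the restriction of $f$ to smooth integers.

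Call $n\le3X$ \emph{degenerate} if its smooth part exceeds $\exp(L^{0.95})$, or if $p^2\mid n$ for some $p>\exp(L^{0.01})$. By Rankin's trick there are $O(X\exp(-L^{0.01}))$ such integers. Consider any weight bounded by $(L\tau(n)\tau(n+h))^{O(1)}$. By Cauchy--Schwarz, its sum over the $n$ for which $n$ or $n+h$ is degenerate is $O(XL^{-K})$ for every $K$. Its sum over the $n$ with $\tau(n)\tau(n+h)>L^K$ is $O(XL^{O(1)-K})$. We discard such integers freely.

Call a power of two $P$ \emph{rich} if $\sum_{P<p\le2P}f(p)/p\ge c/\log P$. By~\eqref{eq:density}, if $c>0$ is small enough, then $[x,x/c]$ contains a rich $P$ for all large $x$. Thus
\begin{equation}\label{eq:ranges}
\sum_{z<p\le z^\lambda}\frac{f(p)}p\gg\log\lambda\qquad(\lambda\ge1.01,\ z\text{ large}).
\end{equation}

We use the following case of the theorem of Nair and Tenenbaum~\cite{nt} (see also Henriot~\cite{henriot}).

\begin{lemma}\label{lemma:nt}
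Let $F\ge0$ satisfy $F(a_1b_1,a_2b_2)\le\tau(a_1a_2)^CF(b_1,b_2)$ whenever $(a_1a_2,b_1b_2)=1$. Then
\[
\sum_{n\le X}F(n,n+h)\ll_{C,h}\frac X{L^2}\sum_{n_1,n_2\le X}\frac{F(n_1,n_2)}{n_1n_2}.
\]
\end{lemma}

The lemma applies to $f(n_1)g(n_2)2^{-N(n_1,n_2)}$ whenever $N$ is non-decreasing for divisibility. In particular $M_f(X)\ll\delta_f$. Conversely, the integers $kp$ with $k\le X^{1/3}$ and $p>X^{1/2}$ give $M_f(X)\gg L^{-1}\sum_{k\le X^{1/3}}f(k)/k\gg\delta_f$. So we may prove Theorem~\ref{thm:main} with an error $o(\delta_f\delta_g)$.

\subsection{Sums over primes and over sifted integers}

The Vinogradov--Korobov zero-free region and Siegel's theorem (see~\cite[Chapter~9]{montgomery}) give, for every $K$,
\begin{equation}\label{eq:pnt}
\sum_{p\le x}\chi(p)p^{it}\log p=\ind{\chi\text{ principal}}\frac{x^{1+it}}{1+it}+O(xL^{-K}).
\end{equation}
This is uniform for $x\ge\frac12\exp(L^{0.7})$, $|t|\le X^3$, and $\chi$ of modulus at most $L^K$.

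\begin{lemma}\label{lemma:bessel}
Let $\exp(L^{0.7})\le P\le X^2$ and $|a_p|\le1$. Consider at most $L^K$ pairs $(\chi_i,t_i)$, where $\chi_i$ is primitive of conductor at most $L^K$ and $|t_i|\le X^2$. Assume that $|t_i-t_{i'}|\ge1$ whenever $i\ne i'$ and $\chi_i=\chi_{i'}$. Then
\[
\sum_i\Bigl|\sum_{P<p\le2P}a_p\chi_i(p)p^{-1-it_i}\Bigr|^2\ll(\log P)^{-2}.
\]
\end{lemma}

\begin{proof}
Let $W\ge\ind{[1,2]}$ be smooth and supported in $[1/2,3]$. Give the prime $p$ the weight $W(p/P)(\log p)/p$. By~\eqref{eq:pnt}, the Gram matrix of the functions $\chi_i(p)p^{-it_i}$ has entries $O(\ind{\chi_i=\chi_{i'}}(1+|t_i-t_{i'}|)^{-2}+L^{-K})$. Its norm is therefore bounded, and the lemma follows by duality.
\end{proof}

Applying the lemma to a subfamily, we see that such a sum over primes exceeds $L^{-K}$ at $O(L^{2K})$ points of any $1$-separated subset of $[-X^2,X^2]$.

\begin{lemma}\label{lemma:sifted}
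Let $X^{0.8}\le N\le X^2$, $q\le\exp(L^{0.99})$ and $|t|\le X^{1.2}$. Let $\mathcal N$ be obtained from a residue class modulo $q$ by removing at most two classes modulo $pq$ for each $p\le y$. If $|\varpi|\le1$ and $\varpi$ has total variation at most $N^{1/8}$, then
\[
\sum_{\substack{n\in\mathcal N\\N<n\le2N}}\varpi(n)n^{it}=\operatorname{dens}(\mathcal N)\int_N^{2N}\varpi(x)x^{it}\,dx+O\Bigl(\frac Nq\exp(-L^{0.05})\Bigr).
\]
\end{lemma}

\begin{proof}
The sum of $n^{it}$ over a class modulo $d$ in an interval $I\subset[N,2N]$ equals $d^{-1}\int_Ix^{it}dx+O(N^{3/4})$. This follows from partial summation if $|t|\le N^{1/2}$, and from the second derivative test otherwise. Inserting $\varpi$ raises the error to $O(N^{7/8})$.

Now replace $\ind{\mathcal N}$ by the upper-bound weights of the fundamental lemma of the sieve, of level $X^{1/100}$ (see~\cite[Chapter~6]{ik}). Both the sum and the expected main term change by $O(Nq^{-1}\exp(-L^{0.1}/100))$. The errors from the individual progressions add up to $O(N^{0.9})$.
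\end{proof}

\section{A decoupling inequality}\label{sec:decoupling}

In this section we bound the operator which will carry the congruence condition. Let $\cP$ be the set of primes in $(\exp(L^{0.01}),\exp(L^{0.02})]$, and let $\rad n$ be the product of the primes \emph{of $\cP$} which divide $n$. We assume that
\begin{equation}\label{eq:AT}
\exp(L^{0.1})\le A\le\exp(L^{0.2}),\qquad A^{1/20}\le T\le A^{1/5},
\end{equation}
and we denote by $\cA$ the set of primes in $(A,2A]$.

Fix $K_1,K_2\ge1$ and put $Q:=L^{K_1+K_2+1}$. For $j\le T$ and $a,b$ coprime to $j$, define
\begin{equation}\label{eq:R}
R_j(a,b):=\sum_{\substack{q\mid j\\q>Q}}\ \sideset{}{^*}\sum_{\chi\bmod q}\chi(a)\ov\chi(b)
=\sum_{\substack{q\mid j\\q>Q}}\sum_{s\mid q}\mu(q/s)\varphi(s)\ind{a\equiv b\ [s]},
\end{equation}
where the star restricts to primitive characters. This is the part of $\varphi(j)\ind{a\equiv b\ [j]}$ which comes from large conductors. It is real and symmetric, and
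\begin{equation}\label{eq:Rbounds}
|R_j(a,b)|\le T,\qquad\sum_{b\in\cA}\frac{|R_j(a,b)|}b\le2\tau_3(j).
\end{equation}
We say that a pair $(j,j')$ is \emph{good} if
\[
\Bigl|\sum_{b\in\cA}\frac{R_j(a,b)R_{j'}(b,a')}b\Bigr|\le L^{-K_2}\quad\text{for all }a,a'\in\cA .
\]

\begin{lemma}\label{lemma:good}
There is a set $\cJ$ of integers in $[1,T]$ with $\sum_{j\le T,\,j\notin\cJ}\tau_3(j)\ll TL^{8-K_1}$ and the following property. For each $j\in\cJ$ we have $\tau_3(j)\le L^{K_1}$, and $(j,j')$ is good for all but at most $TL^{-K_2}$ elements $j'\in\cJ$.
\end{lemma}

\begin{proof}
Put
\[
e(q):=\max_{(\rho,q)=1}\Bigl|\sum_{b\in\cA,\ b\equiv\rho\ [q]}\frac1b-\frac1{\varphi(q)}\sum_{b\in\cA}\frac1b\Bigr|.
\]
Since $T^2\le A^{2/5}$, the Bombieri--Vinogradov theorem gives $\sum_{q\le T^2}\tau(q)e(q)\ll L^{-K}$ for every $K$. Call $(j,j')$ exceptional if $T^2QL^{2K_1}e(jj')>L^{-K_2}$. There are $O(T^2L^{-K})$ exceptional pairs, for every $K$. Let $\cJ$ consist of the $j$ with $\tau_3(j)\le L^{K_1}$ which have at most $\frac12TL^{-K_2}$ exceptional partners. The bound on its complement follows from $\sum_{j\le T}\tau_3(j)^2\ll TL^8$.

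For $j\in\cJ$, at most $\tau(j)T/Q\le\frac12TL^{-K_2}$ integers $j'\le T$ satisfy $\gcd(j,j')>Q$. Suppose that $j'\in\cJ$ is neither of this kind nor an exceptional partner. No primitive character occurs in both $R_j$ and $R_{j'}$. Hence $R_j(a,\rho)R_{j'}(\rho,a')$ has sum zero over the reduced classes $\rho$ modulo $jj'$. By~\eqref{eq:R}, the sum of its absolute values is at most $jj'Q\tau_3(j)\tau_3(j')\le T^2QL^{2K_1}$. So the pair is good.
\end{proof}

Consider now complex weights $w_j(n,n')$, for $j\in\cJ$ and $n,n'\in\ZZ$, such that:
\begin{itemize}
\item[(i)] $w_j(n,n')$ depends only on $j$, $n'-n$, $\rad n$ and $\rad n'$, and vanishes unless $0<|n'-n|\le T^2$;
\item[(ii)] for each $j$, all row sums and column sums of $|w_j|$ are at most $1$;
\item[(iii)] $\sum_j|w_j(n,n')|\le L^{-3K_2}$ for all $n,n'$.
\end{itemize}
Let $X\le Y\le X^2$. On the set of pairs $(n,b)$ with $1\le n\le Y$, $b\in\cA$ and $b\mid n$, define the matrix
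\[
\cK\bigl((n,b),(n',a)\bigr):=\frac1T\sum_{j\in\cJ}w_j(n,n')R_j(a,b).
\]

\begin{prop}\label{prop:decoupling}
With $\lambda:=L^{K_1+1-K_2/2}$, every vector $F$ satisfies
\[
\|\cK F\|_2^2\le\lambda^2\Bigl(\|F\|_2^2+Y\exp(-L^{1/4})\|F\|_\infty^2\Bigr).
\]
\end{prop}

We first check that the weights are almost independent of divisibility by the primes of $\cA$.

\begin{lemma}\label{lemma:independence}
Let $u_1,\ldots,u_m$ be integers, with $m\le3L^{1/4}$. Suppose that $|W(n)|\le1$ and that $W(n)$ depends only on the numbers $\rad(n+u_t)$. If $I$ is an interval of length at most $Y$ and $\rad q=1$, then for every $\rho$
\[
\sum_{n\in I,\ n\equiv\rho\ [q]}W(n)=\frac1q\sum_{n\in I}W(n)+O\bigl(Y\exp(-L^{3/4})\bigr).
\]
\end{lemma}

\begin{proof}
Consider the residue classes $-u_t\bmod p$, for $p\in\cP$ and $t\le m$. Let $S(n)$ be the set of those which contain $n$, and let $\omega:=|S(n)|$. By M\"obius inversion, $W(n)=\sum_{S\subset S(n)}W^*(S)$ with $|W^*(S)|\le2^{|S|}$. Keep only the terms with $|S|\le k:=\lceil L^{3/4}\rceil$. The error is zero if $\omega\le k$, and is otherwise at most
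\[
1+\sum_{i\le k}2^i\binom\omega i\le3^{k+1}\binom\omega{k+1}.
\]
Its sum over $I$ is at most
\[
\frac{Y\bigl(3m\sum_{p\in\cP}1/p\bigr)^{k+1}}{(k+1)!}+(3m|\cP|)^{k+1}\ll Y\exp(-L^{3/4}).
\]
For the truncated sum, the Chinese remainder theorem gives the formula with an error $X^{o(1)}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:decoupling}]
Let $\ell:=\lceil L^{1/4}\rceil$ and $\Pi:=(\cK^*\cK)^\ell$. The spectral theorem gives $\|\cK F\|_2^2\le\lambda^2\|F\|_2^2+\lambda^{2-2\ell}\langle\Pi F,F\rangle$. The matrix $\Pi$ is positive semidefinite, with at most $A^2$ non-zero entries in each row. Hence $\langle\Pi F,F\rangle\le A^2\|F\|_\infty^2\tr\Pi$. Since $A^2\le e^\ell$, it is enough to show that
\begin{equation}\label{eq:trace}
\tr\Pi\le Y(\lambda/e)^{2\ell}.
\end{equation}

Expand the trace over closed walks $(n+u_t,b_t)_{t\in\ZZ/2\ell\ZZ}$ with $u_0=0$, where the step from $t$ to $t+1$ uses the modulus $j_t$. We call $b_t$ a label. Let $W$ be the product of the $2\ell$ weights along the walk.

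Since $|u_t-u_{t'}|<A$, equal labels can occur only at equal positions. When this is so, the conditions $b_t\mid n+u_t$ confine $n$ to one class modulo the product of the distinct labels. We apply Lemma~\ref{lemma:independence} for each choice of $(u_t,j_t,b_t)_t$. The number of choices and the size of the kernels are $\exp(O(L^{0.45}))$, so the total error is $O(Y\exp(-L^{0.7}))$. Up to this error,
\[
\tr\Pi=\sum_\pi\sum_{n,u,j}\frac W{T^{2\ell}}\,\Lambda(\pi,j),\qquad
\Lambda(\pi,j):=\sum_{b}\prod_{Z\in\pi}\frac1{b_Z}\prod_tR_{j_t}(b_t,b_{t+1}).
\]
Here $\pi$ runs over the partitions of $\{0,\ldots,2\ell-1\}$, and $u$ is constant on each block of $\pi$. In $\Lambda$, the blocks $Z$ receive distinct labels $b_Z\in\cA$.

Call the step from $t$ to $t+1$ \emph{old} if it enters a block already visited, and \emph{new} otherwise. The last step is old. Let $o$ be the number of old steps. Let $\cS$ be the set of odd $t$ such that $\{t\}$ is a block and $(j_{t-1},j_t)$ is good. We claim that
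\begin{equation}\label{eq:labels}
|\Lambda(\pi,j)|\le(2\ell L^{-K_2})^{|\cS|}\,(2L^{K_1})^{2\ell}\,T^{o}.
\end{equation}

To see this, fix distinct labels outside $\cS$, and order the blocks so that those of $\cS$ come last. The condition that all labels be distinct is then expressed by the factor
\[
\prod_{t\in\cS}\Bigl(1-\sum_{Z\text{ before }\{t\}}\ind{b_t=b_Z}\Bigr).
\]
Expand it into at most $(2\ell)^{|\cS|}$ terms. No two elements of $\cS$ are adjacent, so each $t\in\cS$ has its own two kernels. In a given term, an index $t$ which is tied to an earlier block contributes at most $T^2/A$. An untied index to which another one is tied contributes at most $T^2$, and there are no more of these than of tied indices. Every other $t\in\cS$ is summed freely and contributes at most $L^{-K_2}$. As $T^4/A\le L^{-2K_2}$, we obtain the first factor in~\eqref{eq:labels}.

Among the remaining kernels, bound those of old steps by $T$. Then sum the remaining labels in reverse order of first appearance, using~\eqref{eq:Rbounds}. This proves~\eqref{eq:labels}.

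Now fix $\pi$, $\cS$ and $n$, and sum $T^{o-2\ell}|W|$ over $u$ and $j$, one step at a time. At an old step the next position is prescribed, so the step contributes at most $L^{-3K_2}$ by~(iii). A new step contributes at most $1$ by~(ii). If a new step leaves an odd singleton $t\notin\cS$, then $(j_{t-1},j_t)$ is not good, and the step contributes at most $L^{-K_2}$ by Lemma~\ref{lemma:good}. Let $o'$ be the number of steps of this last kind.

At most $2o$ indices lie in blocks which are not singletons, and at most $o$ singletons are followed by an old step. Counting the odd indices, we find $\ell\le|\cS|+o'+3o$. Finally, there are at most $(2\ell)^{2\ell}2^\ell$ choices of $(\pi,\cS)$. Therefore
\[
\tr\Pi\le Y\bigl(64\,\ell^3L^{2K_1-K_2}\bigr)^\ell+O\bigl(Y\exp(-L^{0.7})\bigr),
\]
which implies~\eqref{eq:trace}.
\end{proof}

\section{A multilinear estimate}\label{sec:typeII}

In this section $h$ is a fixed non-zero integer of either sign. Let $A,T$ satisfy~\eqref{eq:AT}, and put $C:=A/T$. We consider complex sequences bounded by $1$, with the following supports:
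\begin{itemize}
\item $\alpha$ on $\cA$, $\beta$ on $[1,X/A]$, and $\gamma$ on the primes of $(C,2C]$;
\item $\varepsilon$ on the products of $J$ distinct primes of $\cP$ which lie in $(E,2E]$;
\item $\upsilon$ on the primes of $(U,2U]$, where $\exp(L^{0.7})\le U\le y$;
\item $\sigma$ on the smooth $k\in(N_1,2N_1]$ with $\rad k=1$, where $N_1\le\exp(L^{0.95})$;
\item $\zeta$ on the rough integers of $(N_2,4N_2]$.
\end{itemize}
We set $N:=EUN_1N_2$ and assume that $X/L\le CN\le3X$.

\begin{prop}\label{prop:typeII}
For every $K$ there is $B$ with the following property. Suppose that $B\le J\le L^{0.01}$, and that
\begin{equation}\label{eq:mellin}
\sum_m\zeta(m)\chi(m)m^{-1-it}\ll L^{-B}
\end{equation}
for all $|t|\le X^{1.05}$ and all $\chi$ of modulus at most $L^B$. Then
\[
S:=\sum_n(\alpha*\beta)(n)\,(\gamma*\varepsilon*\upsilon*\sigma*\zeta)(n+h)\ll XL^{-K}.
\]
\end{prop}

Put $H:=\upsilon*\sigma*\zeta$ and $G:=\varepsilon*H$. In both convolutions the prime of $(U,2U]$ determines the whole factorization, so $|G|,|H|\le L$. The function $G$ is supported in $(N,32N]$. We may assume that $\varepsilon\neq0$, so that $E\le\exp(L^{0.03})$ and $N_2=X^{1-o(1)}$. Hypothesis~\eqref{eq:mellin} enters only through the next lemma.

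\begin{lemma}\label{lemma:short}
Let $K'$ be given, and let $B$ be large in terms of $K'$. Let $F=\alpha'*G$, where $|\alpha'|\le\ind{\cA}$. For $q\le L^{K'}$, any class $\rho$ and any integer $1\le H_0\le2|h|T$,
\[
\sum_{x\in\ZZ}\Bigl|\sum_{\substack{x<n\le x+H_0\\n\equiv\rho\ [q]}}F(n)\Bigr|\ll ANT\,L^{-K'}.
\]
\end{lemma}

\begin{proof}
Since $|F|\le L^2$, we may assume that $H_0\ge TL^{-K'-2}\ge E$. Fix the classes modulo $q$ of the first four variables in $F$, and detect the class of the rough variable by characters. At the cost of a factor $L^{O(K')}$, this reduces us to $q=1$, with $\zeta$ twisted by a character.

Write $\widehat F(t):=\sum F(n)n^{-1-it}$, so that $\widehat F=\widehat{\alpha'}\,\widehat\varepsilon\,\widehat\upsilon\,\widehat\sigma\,\widehat\zeta$, each factor being bounded. With $Y_0:=AN$, the usual Parseval bound (see the proof of~\cite[Lemma~14]{mr}) reads
\[
\frac1{Y_0H_0^2}\int\Bigl|\sum_{x<n\le x+H_0}F(n)\Bigr|^2dx\ll\sup_{Z\ge Y_0/H_0}\frac{Y_0}{H_0Z}\int_{-Z}^Z|\widehat F(t)|^2dt .
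\]
By Cauchy--Schwarz, it suffices to bound the right-hand side by $O(L^{4-2K''})$, with $K''$ large in terms of $K'$.

For $Z>X^{1.05}$ this follows from the mean value theorem for Dirichlet polynomials. For smaller $Z$, consider first the $t$ with $|\widehat\varepsilon(t)|\le L^{-K''}$. The same theorem, applied to the other four factors, bounds their part of the integral by $O(L^{4-2K''}(1+ZE/Y_0))$. This is acceptable because $E\le H_0$.

It remains to sum $|\widehat F|^2$ over a $1$-separated set $\mathcal E\subset[-X^{1.05},X^{1.05}]$ on which $|\widehat\varepsilon|>L^{-K''}$. Let $k:=\lceil2L/\log E\rceil$. Then $kJ\ll L^{0.99}$, and the $k$-fold convolution of $\varepsilon$ is bounded by $(kJ)!=X^{o(1)}$. The discrete mean value theorem for $\widehat\varepsilon^{\,k}$ therefore gives $|\mathcal E|\le X^{o(1)}$. By the Hal\'asz--Montgomery inequality~\cite[Theorem~9.6]{ik},
\[
\sum_{t\in\mathcal E}|\widehat\zeta(t)|^2\ll\bigl(1+|\mathcal E|X^{0.525}/N_2\bigr)L\ll L .
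\]
By Lemma~\ref{lemma:bessel}, we have $|\widehat\upsilon|>L^{-K''}$ at only $O(L^{2K''})$ points of $\mathcal E$, and at these we use~\eqref{eq:mellin}. Hence $\sum_{\mathcal E}|\widehat F|^2\ll L^{1-2K''}+L^{2K''-2B}$, which is enough.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:typeII}]
Let $K_0:=2K+2$. We choose $K_1$, $K_2$ and $B$ successively, each large in terms of the previous constants.

\smallskip\noindent\emph{Step 1: dispersion.}
If the prime $c>|h|$ divides $am+h$, then $m$ determines the class of $a$ modulo $c$. By Cauchy--Schwarz and positivity, $|S|^2\ll(XC/A)\,\Sigma$, where
\[
\Sigma:=\sum_{m\in\ZZ}\ \sum_{C<c\le2C}\ \sum_{\rho\bmod c}\Bigl|\sum_{\substack{a\equiv\rho\ [c]\\cl=am+h}}\alpha(a)G(l)\Big|^2
\]
and $c$ now runs over all integers. We must show that $\Sigma\ll ANL^{-2K}$.

Expand the square, with variables $(a,l)$ and $(b,l')$, and write $a-b=jc$. Then $|j|\le T$ and
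\begin{equation}\label{eq:det}
al'-bl=hj.
\end{equation}
Conversely, suppose that $0<j\le T$, that $a-b=jc$, and that~\eqref{eq:det} holds. Then $b(l-l')=j(cl'-h)$. As $b$ is a prime larger than $j$, the number $m:=(l-l')/j$ is an integer, and it satisfies $cl'=bm+h$ and $cl=am+h$.

For given $a,j,c$ there are $O(N/A)$ choices of $l$. So the terms with $|j|\le TL^{-K_0}$ contribute $O(ANL^{2-K_0})$. The terms with $j<0$ are the conjugates of those with $j>0$. Cut the ranges of $a$ and $b$ into intervals of length $AL^{-2K_0}$. In the condition $C<(a-b)/j\le2C$, replace $a$ and $b$ by the left endpoints of their intervals. This affects only values of $c$ within $CL^{-K_0}$ of $C$ or $2C$, and again costs $O(ANL^{2-K_0})$. We are left with $O(L^{4K_0})$ sums of the form
\[
\mathfrak B:=\sum_{j\in I}\ \sum_{a\equiv b\ [j]}\alpha'(a)\alpha''(b)\sum_{al'-bl=hj}G(l)\ov{G(l')},
\]
where $I\subset(TL^{-K_0},T]$ is an interval and $|\alpha'|,|\alpha''|\le\ind{\cA}$. It suffices to prove that $\mathfrak B\ll ANL^{-5K_0}$. We write $\mathfrak B=\mathfrak B^\sharp+\mathfrak B^\flat$ according to
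\[
\ind{a\equiv b\ [j]}=\frac1{\varphi(j)}\sum_{\substack{q\mid j\\q\le Q}}\ \sideset{}{^*}\sum_{\chi\bmod q}\chi(a)\ov\chi(b)+\frac{R_j(a,b)}{\varphi(j)}.
\]

\smallskip\noindent\emph{Step 2: small conductors.}
The term $\mathfrak B^\sharp$ is a sum of at most $Q^2$ expressions
\[
\sum_{n}F_2(n)\sum_{j\in I,\ q\mid j}\frac{F_1(n-hj)}{\varphi(j)},\qquad F_1:=(\ov\chi\alpha'')*G,\quad F_2:=(\chi\alpha')*\ov G .
\]
Insert $1/\varphi(j)=j^{-1}\sum_{s\mid j}\mu^2(s)/\varphi(s)$. The terms with $s>s_0:=Q^2L^{5K_0+5}$ contribute $O(Q^2ANL^5/s_0)$ in total, which is acceptable. For each remaining $s$, remove $1/j$ by partial summation. The inner sum then runs over one class modulo $|h|[q,s]$, in an interval of length at most $2|h|T$. Bounding it by the sum of the absolute values over all classes, we get $\mathfrak B^\sharp\ll ANL^{-5K_0}$ from Lemma~\ref{lemma:short}.

\smallskip\noindent\emph{Step 3: large conductors.}
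For $j\in I$ we have $\varphi(j)\ge TL^{-K_0-1}$, and~\eqref{eq:Rbounds} gives $\sum_{a,b}|R_j(a,b)|\ll A^2\tau_3(j)$. By Lemma~\ref{lemma:good}, the $j\notin\cJ$ contribute $O(ANL^{K_0+11-K_1})$ to $\mathfrak B^\flat$, which is acceptable.

Write $l=ek$ and $l'=e'k'$, so that $G(l)=\varepsilon(e)H(k)$. A common prime factor of $e$ and $e'$ divides $j$, by~\eqref{eq:det}. For given $a,b,j$, this occurs for $O(L\exp(-L^{0.01})N/A)$ values of $l$, so these terms may also be discarded. Let $\mathfrak B'$ be what remains of $\mathfrak B^\flat$.

We now multiply~\eqref{eq:det} by an auxiliary integer $d$. Let $\mathcal D_i$ be the set of products of $i$ distinct primes of $\cP$, and set
\[
r:=\lfloor L^{0.05}\rfloor,\qquad\Delta:=\binom{r+J}J,\qquad S_i:=\sum_{d\in\mathcal D_i}\frac1d,\qquad S_r(ee'):=\sum_{\substack{d\in\mathcal D_r\\(d,ee')=1}}\frac1d .
\]
Since $J\ge B$, we have $\Delta\ge L^{3K_2}$. Counting factorizations gives
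\begin{equation}\label{eq:Sr}
\Delta S_{r+J}\le S_rS_J\le LS_r .
\end{equation}
Also $rS_r\ge S_{r-1}$ and $S_r-S_r(ee')\le2J\exp(-L^{0.01})S_{r-1}$, so that $S_r(ee')\ge S_r/2$.

Given $n,n'$, write $\rad n=de$ and $\rad n'=de'$ with $(e,e')=1$. If $j\in I\cap\cJ$, $d\in\mathcal D_r$, $e,e'\in\mathcal D_J$ and $n'-n=hjd$, put
\[
w_j(n,n'):=\frac1\Delta\cdot\frac{T}{L^{K_0+1}\varphi(j)}\cdot\varepsilon(e)\ov{\varepsilon(e')}\cdot\frac{\sqrt{ee'}}{2E}\cdot\frac{S_r}{2S_r(ee')} .
\]
Otherwise put $w_j(n,n'):=0$. Then $|w_j|\le1/\Delta$. Condition~(i) holds because $d\le\exp(L^{0.07})$. Condition~(ii) holds because either endpoint leaves at most $\Delta$ choices for $d$. Condition~(iii) holds because the two endpoints determine $d$, hence $j$.

If $n=bsk$ with $s\in\mathcal D_{r+J}$ and $\rad k=1$, define
\[
F(n,b):=\alpha''(b)H(k)s^{-1/2},\qquad F'(n,b):=\alpha'(b)\ov{H(k)}s^{-1/2},
\]
and let $F,F'$ vanish elsewhere. They are supported on $n\le Y:=AN\exp(3L^{0.07})$. The non-zero terms of $\sum_vF(v)(\cK F')(v)$ correspond exactly to a term of $\mathfrak B'$ together with some $d\in\mathcal D_r$ coprime to $ee'$, through $n=dbl$ and $n'=dal'$. The factors $s^{-1/2}$ produce the weight $1/(d\sqrt{ee'})$. Summing over $d$, we find
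\[
\mathfrak B'=\frac{4E\Delta L^{K_0+1}}{S_r}\sum_vF(v)(\cK F')(v).
\]
Both $\|F\|_2^2$ and $\|F'\|_2^2$ are $O(L^2S_{r+J}AN/E)$. So is $Y\exp(-L^{1/4})\|F'\|_\infty^2$, because $S_{r+J}/E\ge\exp(-4L^{0.07})$. Proposition~\ref{prop:decoupling} and~\eqref{eq:Sr} now give
\[
\mathfrak B'\ll AN\,L^{K_0+K_1+5-K_2/2},
\]
which is acceptable for large $K_2$.
\end{proof}

\section{A model for the large prime factors}\label{sec:model}

We now show that the values of $f$ and $g$ on rough integers matter only through their twisted Mellin transforms. We then replace these values by short combinations of characters. Set
\[
V:=\prod_{p\le y}\Bigl(1-\frac1p\Bigr),\qquad\rho_f:=\exp\sum_{y<p\le X}\frac{f(p)-1}p,
\]
and fix a small number $\theta>0$.

\subsection{A replacement principle}

\begin{prop}\label{prop:replace}
Let $f,g\in\M$, $h\ne0$ and $K$ be given. Let $\phi,\zeta$ be supported on the rough integers up to $X^2$, and bounded by $L^K$. Suppose that $|\phi|\ll f+\rho_f$ and $|\zeta|\ll g+\rho_g$ on square-free integers. Suppose also that~\eqref{eq:mellin} holds for $|t|\le X^{1.06}$ and moduli up to $L^B$, where $B$ is large in terms of $f,g,K$. Then, for every interval $I\subset[\theta X,X+|h|]$,
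\[
\sum_{n\in I}(f_y*\phi)(n)\,(g_y*\zeta)(n+h)=o(X\delta_f\delta_g).
\]
\end{prop}

\begin{proof}
We may assume that $I\subset[\theta X,X]$. For $1\le i\le R:=\lfloor\frac1{20}\log L\rfloor$, put $z_i:=\exp(2^iL^{0.1})$. Let $x_i(n)$ be the indicator that $n$ has a prime factor in $(z_i^{1.1},z_i^{1.12}]$. Define $x_i'(n)$ in the same way with $(z_i,z_i^{1.01}]$. We restrict the sum to the $n$ such that:
\begin{itemize}
\item[(a)] $x_i(n)x_i'(n+h)=1$ for some $i$;
\item[(b)] $n+h$ has at least $B$ prime factors in $\cP$;
\item[(c)] $n+h$ has a prime factor in $(\exp(L^{0.8}),y]$.
\end{itemize}
To justify this, note that $|f_y*\phi|\ll f+\rho_ff'$ outside the degenerate integers. Here $f'$ is the multiplicative function which agrees with $f$ at powers of primes up to $y$, and equals $1$ at the other prime powers. Thus $\rho_f\delta_{f'}=\delta_f$. The same holds for $g$. Apply Lemma~\ref{lemma:nt} to these majorants with the factor $2^{-N}$, where $N$ counts the indices in~(a), the primes in~(b), or the primes in~(c). The resulting sum factorizes over disjoint ranges of primes. By~\eqref{eq:ranges}, each index $i$ saves a fixed factor in the first case, and the range of primes saves $L^{-c}$ in the other two. So the omitted terms contribute $o(X\delta_f\delta_g)$.

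Expand the indicator $1-\prod_i(1-x_i(n)x_i'(n+h))$ of~(a) into fewer than $L$ products, and choose an index $i$ occurring in each. Write
\[
n=am,\qquad n+h=ceukm'.
\]
Here $a$ and $c$ are primes from the two ranges of index $i$, the prime $u$ is from the range in~(c), $e=\rad(n+h)$, and $m'$ is the rough part of $n+h$. Each of $a,c,u$ can be chosen in several ways. We compensate by Ramar\'e's weight $1/(1+\omega)$, where $\omega$ counts the primes of the same range which divide $m$, respectively $k$. Outside the degenerate integers this is an exact identity, and the summand is a product of functions of the seven variables separately.

We may impose $k\le\exp(L^{0.95})$ and $\tau(m),\tau(e),\tau(k)\le L^{O(1)}$. Then all seven functions are $L^{O(1)}$, and $e$ has $J=O(\log L)$ prime factors. Fix $J$. Split $a,c,e,u,k$ into dyadic ranges, and split $m'$ by a smooth dyadic partition of unity. By Mellin inversion, the latter preserves~\eqref{eq:mellin} for $|t|\le X^{1.05}$. Finally, cut the range of $a$ into $L^{O(1)}$ intervals, so short that $am\in I$ may be replaced by a condition on $m$ alone, with a total error $O(XL^{-3})$.

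After normalization we have $L^{O(1)}$ sums of the kind treated in Proposition~\ref{prop:typeII}, the choice of ranges ensuring~\eqref{eq:AT}. None of the exponents $O(1)$ depends on $B$. So the total is $O(XL^{-3})$ when $B$ is large.
\end{proof}

\subsection{Construction of the model}

Let $\omega_1(k)$ and $\omega_2(k)$ count the prime factors of $k$ in $(X^{\theta^2},X^\theta]$ and in $(X^\theta,\infty)$. Define
\[
f^\flat(m):=\sum_{pp'k=m}\frac{f(p)f(p')f(k)}{(1+\omega_1(k))(1+\omega_2(k))}.
\]
The sum is restricted by the following conditions: $X^{\theta^2}<p\le X^\theta<p'$; the integer $k$ is rough, with $\tau(k)$ at most a large fixed power of $L$; and $X^{0.9}\le PP'k\le4X$, where $P,P'$ are the powers of two with $P<p\le2P$ and $P'<p'\le2P'$.

Then $0\le f^\flat\le L^{O(1)}$, and $f^\flat\le f$ on square-free integers. Put $f^*:=f_y*f^\flat$. Apart from integers which we may discard, $f^*(n)=f(n)$ whenever $n\in(\theta X,2X]$ has a prime factor in both ranges. By Lemma~\ref{lemma:nt} and~\eqref{eq:ranges}, for some $c>0$ and all large $X$,
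\begin{align}
\sum_{n\le X}f(n)g(n+h)&=\sum_{\theta X<n\le X}f^*(n)g^*(n+h)+O(\theta^cX\delta_f\delta_g),\label{eq:trunc2}\\
\sum_{n\le X}f(n)&=\sum_{\theta X<n\le X}f^*(n)+O(\theta^cX\delta_f),\label{eq:trunc1}
\end{align}
with implied constants independent of $\theta$.

Fix a large $B$, and let $\cX$ be the set of primitive characters of conductor at most $L^B$. For $\chi\in\cX$ put $D_\chi(t):=\sum_mf^\flat(m)\ov\chi(m)m^{-1-it}$. Let $\cT$ be the set of integers within distance $L$ of $0$, or of some $t$ with $|t|\le X^{1.06}$ and $\max_{\chi\in\cX}|D_\chi(t)|>L^{-B}$. At such a $t$, one of the dyadic sums over $p$ is at least $L^{-B-O(1)}$. Hence $|\cT|\le L^{O(B)}$ by Lemma~\ref{lemma:bessel}.

Choose a smooth even function $\kappa_1$ supported in $[-1/2,1/2]$, such that $\kappa:=\kappa_1*\kappa_1$ satisfies $\kappa(0)=1/(2\pi)$. With $\widehat\kappa(t):=\int\kappa(z)e^{-itz}dz$, Poisson summation gives $\sum_{\xi\in\ZZ}\widehat\kappa(t-\xi)=1$. We define
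\[
\Phi_{\chi,\xi}(u):=\sum_m\frac{f^\flat(m)\ov\chi(m)}m\,\kappa(u-\log m)\,e^{i\xi(u-\log m)},\qquad\Phi_\chi:=\sum_{\xi\in\cT}\Phi_{\chi,\xi},
\]
and the model
\[
\tilde f(m):=\frac{\ind{m\text{ rough}}}V\sum_{\chi\in\cX}\chi(m)\,\Phi_\chi(\log m).
\]
The function $e^{-i\xi u}\Phi_{\chi,\xi}(u)$ and its derivative are $L^{O(1)}$. This allows us to apply Lemma~\ref{lemma:sifted} to each term of $\tilde f$.

\begin{prop}\label{prop:model}
The function $f^\flat-\tilde f$ satisfies~\eqref{eq:mellin} for $|t|\le X^{1.06}$ and moduli up to $L^B$. Moreover, uniformly in $u$,
\begin{equation}\label{eq:l1}
\sum_{\chi\in\cX}\sum_{\xi\in\cT}|\Phi_{\chi,\xi}(u)|\ll_\theta V\rho_f,
\end{equation}
and the same holds with $\kappa_1$ in place of $\kappa$. In particular $|\tilde f|\ll_\theta\rho_f$.
\end{prop}

\begin{proof}
On rough integers, every character of modulus at most $L^B$ agrees with some $\ov\chi$, where $\chi\in\cX$. Lemma~\ref{lemma:sifted} and the orthogonality of characters give
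\[
\sum_m\frac{\tilde f(m)\ov\chi(m)}{m^{1+it}}=\int\Phi_\chi(u)e^{-itu}du+O(L^{-B})
=D_\chi(t)\sum_{\xi\in\cT}\widehat\kappa(t-\xi)+O(L^{-B}).
\]
So the transform of $f^\flat-\tilde f$ is $D_\chi(t)\sum_{\xi\notin\cT}\widehat\kappa(t-\xi)+O(L^{-B})$. By the definition of $\cT$, either the first factor is at most $L^{-B}$, or the second is smaller than any power of $1/L$. This proves the first assertion.

For~\eqref{eq:l1} we use the two prime variables, as in the proof of Hal\'asz's theorem by Granville, Harper and Soundararajan~\cite{ghs}. Only triples $(P,P',k)$ with $|u-\log(PP'k)|\le3$ contribute, and there are $O(L)$ of these for each $k$. By Fourier inversion, one triple contributes at most
\[
\frac{f(k)}k\int|\widehat\kappa(z)|\sum_{\chi,\xi}\Bigl|\sum_p\frac{f(p)\ov\chi(p)}{p^{1+i(\xi+z)}}\Bigr|\,\Bigl|\sum_{p'}\frac{f(p')\ov\chi(p')}{p'^{\,1+i(\xi+z)}}\Bigr|\,dz\ll_\theta\frac{f(k)}{kL^2},
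\]
where we used Cauchy--Schwarz and Lemma~\ref{lemma:bessel}, with $p^{-iz}$ absorbed into the coefficients. Summing over the triples, we obtain $O_\theta(L^{-1}\exp\sum_{y<p\le X}f(p)/p)$, which is $O_\theta(V\rho_f)$.
\end{proof}

Construct $\tilde g$ in the same way, from functions which we denote by $\Phi'_\psi$. The pointwise bounds on $f^\flat,g^\flat,\tilde f,\tilde g$ are powers of $L$ independent of $B$. We may therefore fix $B$ so large that Proposition~\ref{prop:replace} applies. Using it once as stated, and once with $(g,f,-h)$ in place of $(f,g,h)$, we get
\begin{equation}\label{eq:replaced}
\sum_{\theta X<n\le X}f^*(n)g^*(n+h)=\sum_{\theta X<n\le X}(f_y*\tilde f)(n)\,(g_y*\tilde g)(n+h)+o(X\delta_f\delta_g).
\end{equation}

\section{Correlation of the models}\label{sec:evaluation}

We complete here the proof of Theorem~\ref{thm:main}. For smooth $s,s'$, consider the periodic function of $n$ which equals $\chi(m)\psi(m')$ if $n=sm$ and $n+h=s'm'$ with $m,m'$ rough, and which vanishes otherwise. Let $D(s,s';\chi,\psi)$ be its mean value. The sum on the right of~\eqref{eq:replaced} is equal to
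\begin{equation}\label{eq:expanded}
\frac1{V^2}\sum_{\chi,\psi\in\cX}\sum_{s,s'}f(s)g(s')D(s,s';\chi,\psi)\int_{\theta X}^X\Phi_\chi\Bigl(\log\frac xs\Bigr)\Phi'_\psi\Bigl(\log\frac{x+h}{s'}\Bigr)dx+O(XL^{-3}).
\end{equation}
Indeed, the terms with $\max(s,s')>\exp(L^{0.95})$ are negligible on both sides, by Rankin's trick. For the others, split $n$ into classes modulo $ss'$ times the two conductors; at most $hL^{2B}$ classes occur. Then apply Lemma~\ref{lemma:sifted} to each pair of frequencies $\xi,\xi'$, with $t=\xi+\xi'$. The factor $(1+h/x)^{i\xi'}$ has variation $O_\theta(X^{0.07})$, and is absorbed into $\varpi$.

\subsection{Characters of large conductor}

\begin{lemma}\label{lemma:gauss}
If $p^k$ exactly divides the conductor of $\chi$, with $k\ge1$, then
\[
D(s,s';\chi,\psi)\ll\frac{V^2}{\varphi(s)\varphi(s')}\,p^{(v_p(s')-k)/2}.
\]
The same holds after exchanging $(\chi,s)$ and $(\psi,s')$.
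\end{lemma}

\begin{proof}
Up to a factor of modulus $1$, $D$ is a product of local integrals. Those at primes other than $p$ are bounded by the measure of their support. Let $v:=v_p(s)$ and $v':=v_p(s')$. The integral at $p$ is $\int_{\ZZ_p}F(x)F'(x+h)dx$, where $F(x)=\chi_p(xp^{-v})\ind{v_p(x)=v}$, and $F'$ is defined likewise from $\psi_p$ and $v'$.

The Fourier transform of $F$ is supported on the fractions $a/p^{k+v}$ with $p\nmid a$, where it is $\ov{\chi_p}(a)$ times a constant of modulus $p^{-v-k/2}$. On these fractions, the transform of $F'$ is $\ov{\psi_p}(a)$ times a constant, which is $O(p^{-(k+v+v')/2})$ by Parseval. The remaining sum over $a$ is a Gauss sum modulo $p^{k+v}$ at the frequency $\pm h$, hence is $O(p^{(k+v)/2})$. So the integral is $O(p^{-v-v'}p^{(v'-k)/2})$.
\end{proof}

Let $\cX_0$ be the finite set of primitive characters whose conductor is divisible by no prime power larger than $w_0$. We take $w_0$ so large that $\cX_0$ contains $\Xi_f$ and $\Xi_g$. Uniformly in $p$,
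\[
\sum_{s'}\frac{g(s')p^{v_p(s')/2}}{\varphi(s')}\ll\exp\sum_{p'\le y}\frac{g(p')}{p'}.
\]
In~\eqref{eq:expanded}, sum successively over $\psi$, $s'$, $\chi$ and $s$, using Lemma~\ref{lemma:gauss} and~\eqref{eq:l1}. We find that the characters $\chi\notin\cX_0$ contribute $O_\theta(w_0^{-1/2}X\delta_f\delta_g)$. By symmetry, so do the $\psi\notin\cX_0$.

Next take $w>\max(w_0,h)$, and put $V_w:=\prod_{p\le w}(1-1/p)$. Write $s=s_0s_1$, where $s_0$ is composed of the primes up to $w$ and $s_1$ of those in $(w,y]$, and do the same for $s'$. For $\chi,\psi\in\cX_0$ we have
\[
D(s,s';\chi,\psi)=D_w(s_0,s_0';\chi,\psi)\,\ov\chi(s_1)\ov\psi(s_1')\,D'(s_1,s_1').
\]
Here $D_w$ is defined like $D$ with $w$ in place of $y$, and $D'$ is the density of the $n$ such that $n$ and $n+h$ have parts $s_1$ and $s_1'$ at the primes of $(w,y]$. At each such prime, the joint law of the two valuations differs from the product of its marginals by $O(p^{-2})$, even after weighting by $f$ and $g$. We may therefore replace $D'$ by $(V/V_w)^2/(s_1s_1')$, at a cost $O_\theta(w^{-1}X\delta_f\delta_g)$. Define
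\[
Z_f:=\sum_{s_0}\frac{f(s_0)}{s_0},\qquad\Psi_\chi(u):=Z_f\sum_{s_1}\frac{f(s_1)\ov\chi(s_1)}{s_1}\,\Phi_\chi(u-\log s_1),
\]
and $Z_g,\Psi'_\psi$ similarly. By~\eqref{eq:l1}, $\|\Psi_\chi\|_\infty\ll_\theta\delta_f$, uniformly in $w$. What remains of~\eqref{eq:expanded} is
\begin{equation}\label{eq:remaining}
\sum_{\chi,\psi\in\cX_0}\sum_{s_0,s_0'}\frac{f(s_0)g(s_0')D_w(s_0,s_0';\chi,\psi)}{V_w^2Z_fZ_g}\int_{\theta X}^X\Psi_\chi\Bigl(\log\frac x{s_0}\Bigr)\Psi'_\psi\Bigl(\log\frac{x+h}{s_0'}\Bigr)dx .
\end{equation}
Since $V_wZ_f=\prod_{p\le w}m_p(f)$, the coefficients in front of the integral have sum $\fS_w(\chi,\psi)$ over $s_0,s_0'$. This sum converges absolutely.

\subsection{Slow variation}

The positivity of $f$ now forces $\Psi_\chi$ to be almost constant.

\begin{lemma}\label{lemma:slow}
Fix $\theta$, $w$, $\chi\in\cX_0$ and $v_0>0$. Then $\Psi_\chi(u+v)-\Psi_\chi(u)=o(\delta_f)$, uniformly for real $u$ and $|v|\le v_0$.
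\end{lemma}

\begin{proof}
Let $P\in[\exp(L^{0.7}),y/2]$ be rich, and put $\lambda_P:=\sum_{P<p\le2P}f(p)/p$. Let $\nu_P$ be the measure with mass $f(p)\ov\chi(p)/(p\lambda_P)$ at $\log p$, for $P<p\le2P$. We claim that, for some $c>0$,
\begin{equation}\label{eq:gap}
|\widehat\nu_P(t)|\le1-c\min(1,t^2)\qquad(|t|\le X^2).
\end{equation}
Fix a small $\epsilon>0$. The primes of $(P,2P]$ for which $p^{it}$ lies in a given arc of length $\epsilon\min(1,|t|)$ form a proportion $O(\epsilon\log(1/\epsilon))$. For $|t|\le1$ this is the prime number theorem. For $|t|>1$ it follows from~\eqref{eq:pnt}, on majorizing the arc by a Fej\'er kernel. Now $\chi$ takes boundedly many values, $f(p)$ is bounded, and $P$ is rich. So, for small $\epsilon$, at most half the mass of $|\nu_P|$ has $\chi(p)p^{it}$ in any one arc of this length. This proves~\eqref{eq:gap}.

Let $\nu$ be the convolution of $R$ such measures with the second difference of step $v$. It is supported in an interval of length $O(R+1)$, and
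\[
|\widehat\nu(t)|\le\min(4,v^2t^2)\bigl(1-c\min(1,t^2)\bigr)^R\qquad(|t|\le X^2).
\]
Write $\kappa_{1,\xi}(z):=\kappa_1(z)e^{i\xi z}$. Fourier inversion gives $\|\nu*\kappa_{1,\xi}\|_\infty\ll(R+1)^{-3/2}+X^{-1}$, uniformly for $\xi\in\cT$. Each $\Phi_{\chi,\xi}$ is the convolution of $\kappa_{1,\xi}$ with its own analogue built from $\kappa_1$. Hence~\eqref{eq:l1} yields
\begin{equation}\label{eq:damped}
\|\nu*\Phi_\chi\|_\infty\ll\bigl((R+1)^{-1/2}+(R+1)/X\bigr)V\rho_f .
\end{equation}

The sum over $s_1$ which defines $\Psi_\chi$ is a convolution over the primes of $(w,y]$. Consider the factor coming from the rich intervals above. Up to an error $O(\exp(-L^{0.6}))$ in total variation, it equals
\[
\sum_{R\ge0}\frac1{R!}\Bigl(\sum_P\lambda_P\nu_P\Bigr)^{*R}.
\]
This is $e^\lambda$ times a mixture of $R$-fold convolutions, where $R$ has a Poisson law of mean $\lambda:=\sum_P\lambda_P\asymp\log L$. Averaging~\eqref{eq:damped}, we see that the second difference of $\Psi_\chi$ is uniformly $o(\delta_f)$.

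Finally, for every integer $n\ge1$, the first difference is at most $2\|\Psi_\chi\|_\infty/n$ plus $n$ times the supremum of the second difference. The lemma follows.
\end{proof}

We next identify the value of $\Psi_\chi$. We denote the trivial character by $1$.

\begin{lemma}\label{lemma:value}
For fixed $\theta,w$ and large $X$, we have $\Psi_1(L)=M_f(X)+O(\theta^c\delta_f)$. Moreover, for $\chi\in\Xi_f$,
\[
\Psi_\chi(L)-\Psi_1(L)\ll_\theta\delta_f\Bigl(\frac1w+\sum_{p>w,\ \chi(p)\ne1}\frac{f(p)}p\Bigr).
\]
\end{lemma}

\begin{proof}
Let $F(n):=\sum_{s_1m=n}f(s_1)f^\flat(m)$, which is a sum over the factorizations $n=s_1kpp'$. Summing first over $p'$, which is confined to boundedly many dyadic intervals, we see that
\begin{equation}\label{eq:Fbound}
Z_f\sum_{x<n\le2x}\frac{F(n)}n\ll_\theta\delta_f\qquad(x>0).
\end{equation}
Let $W$ be smooth with compact support. Since $\cT$ contains all integers of $[-L,L]$, the Fourier series of $z\mapsto\kappa(z)W(x+z)$ gives
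\[
\sum_{\xi\in\cT}\int\kappa(z)e^{i\xi z}W(x+z)\,dz=W(x)+O(L^{-1}),
\]
and both sides vanish for large $|x|$. Integrating $\Psi_\chi(u)W(u-L)$ and using Lemma~\ref{lemma:slow}, we obtain
\begin{equation}\label{eq:tested}
\Psi_\chi(L)\int W=Z_f\sum_n\frac{F(n)\ov\chi(n)}n\,W(\log n-L)+o(\delta_f).
\end{equation}

Take $\chi=1$, translate $W$ by $\log s_0$, and sum with the weights $f(s_0)/(s_0Z_f)$. By~\eqref{eq:Fbound} and dominated convergence, \eqref{eq:tested} also holds with $f^*$ in place of $Z_fF$. As $f^*\ge0$, we may approximate $e^z\ind{(\log\theta,0]}(z)$ from above and below by smooth functions. This gives
\[
\frac1X\sum_{\theta X<n\le X}f^*(n)=(1-\theta)\Psi_1(L)+o(\delta_f),
\]
and the first assertion follows from~\eqref{eq:trunc1}.

For the second, subtract two instances of~\eqref{eq:tested}. Only those $n$ remain which have a prime factor where $\chi\ne1$. We bound their contribution as in~\eqref{eq:Fbound}, summing first over $p'$, or over $p$ if that prime factor is $p'$ itself. The sum over the exceptional prime and its powers produces the stated factor.
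\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lemma:slow} and dominated convergence, \eqref{eq:remaining} equals
\[
(1-\theta)X\sum_{\chi,\psi\in\cX_0}\fS_w(\chi,\psi)\,\Psi_\chi(L)\,\Psi'_\psi(L)+o(X\delta_f\delta_g).
\]
As $w\to\infty$, we have $\fS_w(\chi,\psi)\to0$ for the finitely many pairs outside $\Xi_f\times\Xi_g$. For the other pairs we use Lemma~\ref{lemma:value}. Collecting the errors from~\eqref{eq:trunc2} onwards, and letting first $X$ and then $w$ tend to infinity, we arrive at
\[
\limsup_{X\to\infty}\frac1{\delta_f\delta_g}\Bigl|\frac1X\sum_{n\le X}f(n)g(n+h)-\fS_{f,g}(h)M_f(X)M_g(X)\Bigr|\le O(\theta^c)+O_\theta(w_0^{-1/2}).
\]
We conclude by letting $w_0\to\infty$, and then $\theta\to0$.
\end{proof}

The function $\Psi_1/Z_f$ does not involve the primes up to $w$. So Lemma~\ref{lemma:value} also shows that, if $f,f'\in\M$ differ only at the powers of finitely many primes, then
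\begin{equation}\label{eq:ratio}
\frac{M_{f'}(X)}{M_f(X)}\longrightarrow\prod_p\frac{m_p(f')}{m_p(f)}.
\end{equation}

\section{Twin $\B$-free integers and other consequences}\label{sec:consequences}

\subsection{The pair formula without summability}

\begin{theo}\label{thm:twin}
Let $\B\subset\{2,3,\ldots\}$ consist of pairwise coprime integers, and suppose that the primes in $\B$ have upper relative density less than $1$. Then the limit in~\eqref{eq:mirsky} exists for every $h\ge1$. Formula~\eqref{eq:mirsky} holds as soon as
\begin{equation}\label{eq:noobstruction}
\sum_{p\notin\B,\ \chi(p)\ne1}\frac1p=\infty\quad\text{for every non-principal character }\chi .
\end{equation}
\end{theo}

Condition~\eqref{eq:noobstruction} is automatic when the upper density is less than $1/2$. Under it, the product in~\eqref{eq:mirsky} is positive for $h=2$, so twin $\B$-free integers exist in the expected number. Some condition is needed: if $\B$ consists of the primes $p\not\equiv1\ [3]$, then every $\B$-free integer is $1$ modulo $3$.

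\begin{proof}
Let $f\in\M$ be the indicator of the integers with no prime factor belonging to $\B$. The composite elements of $\B$ have distinct least prime factors, so at most $\sqrt x$ of them lie below $x$. Let $\eta_z$ be the product of $f$ and of the factors $\ind{b\nmid n}$, for composite $b\in\B$ with $b\le z$. We have
\[
\ind{b\nmid n}=1-\prod_{p^k\parallel b}\bigl(1-\ind{p^k\nmid n}\bigr).
\]
Hence $\eta_z$ is a finite linear combination of functions of $\M$, each differing from $f$ at finitely many primes. By~\eqref{eq:ratio}, $M_{\eta_z}/M_f$ tends to $\prod(1-1/b)$, the product being over these $b$. By Theorem~\ref{thm:main} and bilinearity, the limit in~\eqref{eq:mirsky} exists for $\eta_z$. Under~\eqref{eq:noobstruction} the group $\Xi_f$ is trivial. The local integrals at the primes dividing each $b$ then recombine into the factor $(1-t_b/b)/(1-1/b)^2$.

It remains to let $z\to\infty$. For a composite $b\in\B$ with $b\le L^{10}$, the upper-bound sieve shows that $O(X\delta_f^2/b)$ integers $n\le X$ satisfy $f(n)f(n+h)=1$ with $b$ dividing $n$ or $n+h$. The composite $b>L^{10}$ account trivially for $O(XL^{-5})$ integers in total. So, for large $X$, replacing $\eta_z$ by $\eta$ changes the correlation sum by $O(z^{-1/2}X\delta_f^2)$. In the same way it changes the mean by $O(z^{-1/2}\delta_f)$. The theorem follows.
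\end{proof}

\subsection{Sums of two squares}

\begin{corollary}\label{cor:squares}
Let $h\ge1$. Put $c_h:=1$ if $h$ is odd, and $c_h:=2-3\cdot2^{-k}$ if $2^k\parallel h$ with $k\ge1$. The number of $n\le X$ such that $n$ and $n+h$ are both sums of two squares is asymptotic to
\[
\frac{c_h}2\prod_{\substack{p\equiv3\ [4]\\p^k\parallel h}}\frac{1-p^{-k-1}}{1-p^{-1}}\cdot\frac X{\log X}.
\]
\end{corollary}

\begin{proof}
Let $f$ be the indicator of the sums of two squares. Then $\Xi_f=\{1,\chi_4\}$, where $\chi_4$ is the character of conductor $4$, and Landau's theorem gives
\[
M_f(X)^2\sim\frac1{2\log X}\prod_{p\equiv3\ [4]}(1-p^{-2})^{-1}.
\]
For odd $p$ the local factor does not depend on the characters. It equals $1$ if $p\equiv1\ [4]$. If $p\equiv3\ [4]$ and $p^k\parallel h$ with $k\ge0$, then $v_p(x)$ and $v_p(x+h)$ are both even with probability $(p-p^{-k})/(p+1)$, while $m_p(f)=p/(p+1)$. So the factor is $(1-p^{-2})(1-p^{-k-1})/(1-p^{-1})$.

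At $p=2$, the pair $(1,1)$ contributes $1$ and the mixed pairs contribute $0$. The pair $(\chi_4,\chi_4)$ contributes $0$ for odd $h$. If $2^k\parallel h$ with $k\ge1$, the regions $v_2(x)\le k-2$, $v_2(x)=k-1$ and $v_2(x)\ge k$ contribute to it $1-2^{1-k}$, $-2^{-k}$ and $0$ respectively. In both cases the total is $c_h$.
\end{proof}

\subsection{The additive divisor problem}

For $f=\tau_k$ the group $\Xi_f$ is trivial, $m_p(f)=(1-1/p)^{1-k}$, and $M_f(X)\sim(\log X)^{k-1}/(k-1)!$. Theorem~\ref{thm:main} thus takes the following form.

\begin{corollary}\label{cor:divisor}
For all $k,l\ge2$ and $h\ge1$,
\[
\sum_{n\le X}\tau_k(n)\tau_l(n+h)\sim c_{k,l}(h)\,X(\log X)^{k+l-2},
\]
where
\[
c_{k,l}(h):=\frac1{(k-1)!\,(l-1)!}\prod_p\Bigl(1-\frac1p\Bigr)^{k+l-2}\int_{\ZZ_p}\tau_k\bigl(p^{v_p(x)}\bigr)\tau_l\bigl(p^{v_p(x+h)}\bigr)\,dx>0 .
\]
\end{corollary}

\subsection{Longer patterns}

Identity~\eqref{eq:det} is specific to pairs, and our argument does not extend to three points. We nevertheless expect the whole pattern formula of~\cite{alr} to survive.

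\begin{conjecture}
Let $\B$ be as in Theorem~\ref{thm:twin} and satisfy~\eqref{eq:noobstruction}. Let $F$ be a finite set of non-negative integers, occupying $t(F,b)$ classes modulo $b$. Then
\[
\lim_{X\to\infty}\frac1{XM_\eta(X)^{|F|}}\sum_{n\le X}\prod_{h\in F}\eta(n+h)=\prod_{b\in\B}\frac{1-t(F,b)/b}{(1-1/b)^{|F|}}.
\]
\end{conjecture}

\begin{thebibliography}{99}

\bibitem{ck} R.~D. Connors and J.~P. Keating, \emph{Two-point spectral correlations for the square billiard}, J. Phys. A \textbf{30} (1997).

\bibitem{cg} J.~B. Conrey and S.~M. Gonek, \emph{High moments of the Riemann zeta-function}, Duke Math. J. \textbf{107} (2001).

\bibitem{dt} S.~Drappeau and B.~Topacogullari, \emph{Combinatorial identities and Titchmarsh's divisor problem for multiplicative functions}, Algebra Number Theory \textbf{13} (2019).

\bibitem{dkkl} A.~Dymek, S.~Kasjan, J.~Ku\l aga-Przymus and M.~Lema\'nczyk, \emph{$\B$-free sets and dynamics}, Trans. Amer. Math. Soc. \textbf{370} (2018).

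\bibitem{alr} E.~H. El Abdalaoui, M.~Lema\'nczyk and T.~de la Rue, \emph{A dynamical point of view on the set of $\B$-free integers}, Int. Math. Res. Not. (2015), no.~16.

\bibitem{fk} Z.~F\"uredi and J.~Koml\'os, \emph{The eigenvalues of random symmetric matrices}, Combinatorica \textbf{1} (1981).

\bibitem{ghs} A.~Granville, A.~J. Harper and K.~Soundararajan, \emph{A new proof of Hal\'asz's theorem, and its consequences}, Compos. Math. \textbf{155} (2019).

\bibitem{hr} H.~A. Helfgott and M.~Radziwi\l\l, \emph{Expansion, divisibility and parity}, arXiv:2103.06853.

\bibitem{henriot} K.~Henriot, \emph{Nair--Tenenbaum bounds uniform with respect to the discriminant}, Math. Proc. Cambridge Philos. Soc. \textbf{152} (2012); erratum, \textbf{157} (2014).

\bibitem{hooley} C.~Hooley, \emph{On the intervals between numbers that are sums of two squares III}, J. Reine Angew. Math. \textbf{267} (1974).

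\bibitem{indlekofer} K.-H. Indlekofer, \emph{Scharfe untere Absch\"atzung f\"ur die Anzahlfunktion der $B$-Zwillinge}, Acta Arith. \textbf{26} (1974).

\bibitem{ingham} A.~E. Ingham, \emph{Some asymptotic formulae in the theory of numbers}, J. London Math. Soc. \textbf{2} (1927).

\bibitem{ik} H.~Iwaniec and E.~Kowalski, \emph{Analytic number theory}, Amer. Math. Soc., 2004.

\bibitem{lichtman} J.~D. Lichtman, \emph{Improved bounds for the binary Chowla conjecture}, arXiv:2611.28392.

\bibitem{linnik} Yu.~V. Linnik, \emph{The dispersion method in binary additive problems}, Amer. Math. Soc., 1963.

\bibitem{mr} K.~Matom\"aki and M.~Radziwi\l\l, \emph{Multiplicative functions in short intervals}, Ann. of Math. \textbf{183} (2016).

\bibitem{mrt} K.~Matom\"aki, M.~Radziwi\l\l\ and T.~Tao, \emph{Correlations of the von Mangoldt and higher divisor functions II: divisor correlations in short ranges}, Math. Ann. \textbf{374} (2019).

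\bibitem{mirsky} L.~Mirsky, \emph{Arithmetical pattern problems relating to divisibility by $r$th powers}, Proc. London Math. Soc. \textbf{50} (1949).

\bibitem{montgomery} H.~L. Montgomery, \emph{Ten lectures on the interface between analytic number theory and harmonic analysis}, Amer. Math. Soc., 1994.

\bibitem{nt} M.~Nair and G.~Tenenbaum, \emph{Short sums of certain arithmetic functions}, Acta Math. \textbf{180} (1998).

\bibitem{ngthom} N.~Ng and M.~Thom, \emph{Bounds and conjectures for additive divisor sums}, Funct. Approx. Comment. Math. \textbf{60} (2019).

\bibitem{openai} OpenAI, \emph{Ordinary two-point correlations of multiplicative functions}, preprint, September 2026, github.com/openai/math.

\bibitem{openai2} OpenAI, preprint on the joint Dickman law for consecutive integers, 2026 (cited from memory).

\bibitem{pilatte} C.~Pilatte, \emph{Improved bounds for the two-point logarithmic Chowla conjecture}, arXiv:2310.19357.

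\bibitem{tao} T.~Tao, \emph{The logarithmically averaged Chowla and Elliott conjectures for two-point correlations}, Forum Math. Pi \textbf{4} (2016).

\end{thebibliography}

\end{document}
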